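# Base change for THH along Galois extensions: a classification, with applications to K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mathew showed by an example that topological Hochschild homology can fail base change along a faithful Galois extension of ring spectra. We prove that the error term is always killed by a power of the order of the Galois group. We classify the torsion orders that occur, and we show that base change holds if and only if one explicit mod $p$ class vanishes for each subgroup of prime order $p$. As a consequence, $T(n)$-localized algebraic K-theory satisfies descent along every faithful finite Galois extension for all $n\ge2$. For rational ring spectra we prove descent at all heights.

## 1. Introduction

A *ring* is an $\mathbb E_\infty$-ring spectrum unless stated otherwise, and $G$ is a finite group. A map of rings $A\to B$ has a base-change map
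$$\beta\colon \mathrm{THH}(A)\otimes_AB\longrightarrow \mathrm{THH}(B).$$
Following Rognes [Ro], an $A$-algebra $B$ with $G$-action is *$G$-Galois* if $A\to B^{hG}$ and $h\colon B\otimes_AB\to\prod_GB$ are equivalences. It is *faithful* if $B\otimes_A-$ is conservative. Mathew [M1] asked when $\beta$ is an equivalence for a Galois extension.

### Previously known results

The map $\beta$ is an equivalence for étale maps [WG], [MM], [M1, Thm. 1.3]. More generally, it is an equivalence for Ramzi's absolutely separable algebras [Ra, Cor. 7.15].

For a faithful Galois extension, Mathew [M1, Thm. 4.5] proved that $\beta$ is an equivalence if each $A_{(p)}$ is $L_n^f$-local for some $n$ and, in addition,
$$\text{the transfer }K_0(B)\otimes\mathbb Q\to K_0(A)\otimes\mathbb Q\text{ is surjective.}\tag{$*$}$$
His main theorem [M1, Thm. 1.2] is a counterexample: base change fails for the map on mod $p$ cochains induced by the degree $p$ cover of the circle.

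The parallel question in K-theory is whether the maps
$$L_{T(n)}K(A)\to L_{T(n)}\big(K(B)^{hG}\big)\to\big(L_{T(n)}K(B)\big)^{hG}\tag{$D_n$}$$
are equivalences. Clausen, Mathew, Naumann and Noel proved this for all $n$ assuming $(*)$ [CMNN1]. Without $(*)$, they proved $(D_{n+1})$ for $p$-groups $G$ in two cases: faithful extensions with $L_{T(n)}(A^{tC_p})=0$, and $T(n)$-local extensions [CMNN2]. Burklund and Clausen have announced $T(n+1)$-local descent for $T(n)$-local extensions with arbitrary finite $G$; see [J, Rem. 3.30].

### New results

For $g\in G$, let $\Theta_g=\Theta_g(B)$ be the coequalizer of $\mathrm{id},g\colon B\rightrightarrows B$ in rings. This is the $g$-twisted THH of $B$, and $\Theta_1=\mathrm{THH}(B)$. Let $N(g)$ be the characteristic of $\pi_0\Theta_g$. Thus $N(g)=1$ means $\Theta_g=0$.

For a Galois extension there is a formal splitting
$$\mathrm{THH}(A)\otimes_AB\simeq\prod_{g\in G}\Theta_g,$$
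and $\beta$ is the projection to $\Theta_1$ (see §3). So the function $N$ on $G\setminus\{1\}$ measures the failure of base change.

**Theorem A (classification).** *For every $G$-Galois extension, faithful or not, the function $N$ on $G\setminus\{1\}$ has the following properties.*

1. *If the order of $g$ is not a prime power, then $N(g)=1$. If it is a power of $p$, then $N(g)=p^r$ for some $r\geq0$.*
2. *$N$ is invariant under conjugation.*
3. *$N(g)$ divides $N(g^i)$ whenever $g^i\ne1$.*

*Conversely, every function with these three properties comes from a faithful $G$-Galois extension.*

Now suppose the extension is faithful, and let $H\le G$ have prime order $p$. The unit gives a map $\mathbb F_p^{hH}\to(B\otimes\mathbb F_p)^{hH}\simeq B^{hH}\otimes\mathbb F_p$. Let $x_H\in H_{-1}(B^{hH};\mathbb F_p)$ be the image of a generator of $H^1(H;\mathbb F_p)$. Connes' operator gives a class
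$$dx_H\in H_0(\mathrm{THH}(B^{hH});\mathbb F_p).$$

**Theorem B (criterion).** *For a faithful $G$-Galois extension, $\beta$ is an equivalence if and only if $dx_H=0$ for every subgroup $H\le G$ of prime order.*

An $A$-algebra $B$ is *separable* if $B\otimes_AB\to B$ is the projection onto the factor cut out by an idempotent $e$. Étale and Galois extensions are separable.

**Theorem C.** *Let $B$ be a separable $A$-algebra. Then $\beta$ is the projection from a product $\mathrm{THH}(B)\times D$, where the ring $D$ is killed by a positive integer. Moreover:*

1. *$L_n^f\beta$ is an equivalence for every $n$ and every prime.*
2. *$\beta$ is an equivalence if, for every prime $p$, the image of $e$ in $H_0(B\otimes_AB;\mathbb F_p)$ lifts to $H_0(B\otimes B;\mathbb F_p)$.*

The hypothesis in (2) holds for étale maps. It is vacuous if $A\otimes\mathbb F_p=0$ for all $p$, for example if each $A_{(p)}$ is $L_n^f$-local for some $n$. So Theorem C removes both $(*)$ and faithfulness from [M1, Thm. 4.5].

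**Theorem D (K-theory).** *Let $A\to B$ be any faithful $G$-Galois extension.*

1. *The maps $(D_n)$ are equivalences for every prime and every $n\ge2$.*
2. *If $A$ is a $\mathbb Q$-algebra, then $[B]=|G|$ in $K_0(A)\otimes\mathbb Q$. Hence $(*)$ holds, and the maps $(D_n)$ are equivalences for all $n\ge0$.*

Part (1) has no hypothesis on $K_0$, on $G$, or on the height of $A$. I do not settle $(*)$, or $(D_n)$ for $n\le1$, for general $A$.

In §8 the same methods give the Ausoni–Rognes descent conjecture for all finite groups. In view of the announcement of Burklund and Clausen, I claim no priority for that corollary. I have not seen their argument.

## 2. Standard inputs

For $n\ge1$ we choose the telescope $T(n)$ to be an $\mathbb E_1$-ring. Bounded above spectra are $T(n)$-acyclic. We use the following facts.

**(L)** $\mathrm{Map}(\mathrm{THH}(A),C)$ is the free loop space of $\mathrm{Map}(A,C)$ [MSV].

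**(G)** A $G$-Galois extension is faithful if and only if $B^{tG}=0$. Faithful Galois extensions are stable under base change. For such an extension, $B^{hH}\to B$ is faithful $H$-Galois for every $H\le G$ [Ro, 6.3.3, 7.1.1, 7.2.3], and $\mathrm{Mod}(A)\simeq\mathrm{Mod}(B)^{hG}$ [M1, Prop. 4.1]. These statements also hold in $T(n)$-local spectra.

**(N)** If a ring $R$ is killed by a positive integer, then $R$ is $T(n)$-acyclic for all $n\ge1$ and all primes. If moreover $R\otimes\mathbb F_p=0$ for all $p$, then $R=0$. Both statements follow from the solution of May's nilpotence conjecture [MNN].

## 3. Unipotent monodromy

Let $A\to B$ be a map of rings. For a ring $C$, put $X=\mathrm{Map}(A,C)$ and $Y=\mathrm{Map}(B,C)$. By (L), a map $\mathrm{THH}(A)\otimes_AB\to C$ is a point $\iota\in Y$ together with a loop $\gamma$ in $X$ based at $\iota|_A$.

By path lifting, this is the same as a pair $(\iota,\iota')\in Y\times_XY$ together with a path in $Y$ from $\iota$ to $\iota'$. Hence
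$$\mathrm{THH}(A)\otimes_AB\simeq(B\otimes_AB)\otimes_{B\otimes B}B.\tag{3.1}$$
Under (3.1), $\beta$ is induced by the multiplication $B\otimes_AB\to B$.

Suppose $G$ acts on the $A$-algebra $B$. The $g$-th component of $h$ corresponds to the pairs $(\iota,\iota g)$. The ring $\Theta_g$ corepresents a point $\iota$ with a path from $\iota$ to $\iota g$. So base change of $h$ gives a map
$$\mathrm{THH}(A)\otimes_AB\to\prod_{g\in G}\Theta_g.\tag{3.2}$$
It is a $W$-equivalence for every spectrum $W$ for which $h$ is one. This proves the splitting stated in §1.

Transport around $\gamma$ gives a symmetric monoidal natural automorphism $t$ of the functor $C\otimes_A-\colon\mathrm{Mod}(A)\to\mathrm{Mod}(C)$. The fibre of $Y\to X$ is the space of $C$-algebra maps $C\otimes_AB\to C$, and $\gamma$ acts on it through $t$. We orient $t$ so that
$$\iota'\simeq\iota\circ t\colon C\otimes_AB\to C.\tag{3.3}$$

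The next observation is used for cochain algebras in [M2, §8] and [MS, §4.2].

**Lemma 3.1.** *For every spectrum $W$ and every $A$-module $M$, each element of $\pi_*(W\otimes C\otimes_AM)$ is killed by a power of $t-1$.*

*Proof.* The functor $M\mapsto W\otimes(C\otimes_AM)[(t-1)^{-1}]$ preserves colimits. It vanishes on $A$, where $t$ is the identity. So it vanishes on all modules. ∎

**Proposition 3.2.** *Let $G$ act on an $A$-algebra $B$, and let $W$ be an $\mathbb E_1$-ring such that $W\otimes h$ is an equivalence. Let $g\in G$ have order $m>1$. If $m$ is not a prime power, then $W\otimes\Theta_g=0$. If $m$ is a power of a prime $\ell$, then $W\otimes\Theta_g$ is killed by a power of $\ell$.*

*Proof.* Take $C=\Theta_g$ with its universal path, so that $\iota t\simeq\iota g$. By hypothesis, the maps $\iota k$ for $k\in G$ identify $\pi_0(W\otimes C\otimes_AB)$ with the set of functions $f\colon G\to\pi_0(W\otimes C)$.

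By naturality, $t$ commutes with the action of $G$ on $B$. So $\iota kt\simeq\iota tk\simeq\iota gk$, which says that $(tf)(k)=f(gk)$.

Apply Lemma 3.1 to the characteristic function of $1\in G$. It shows that, for some $j$, all $m$ coefficients of
$$(z-1)^j\in\mathbb Z[z]/(z^m-1)$$
vanish in $\pi_0(W\otimes C)$. Their greatest common divisor $c$ therefore kills $W\otimes C$.

If a prime $\ell$ divides $c$, then $z^m-1$ divides $(z-1)^j$ in $\mathbb F_\ell[z]$. This forces $m$ to be a power of $\ell$. Hence $c\neq0$, and $c$ has the stated form. ∎

**Proof of Theorem C.** Write $B\otimes_AB=B\times B'$, with $e=(1,0)$. By (3.1), $\beta$ is a projection with complementary factor $D=B'\otimes_{B\otimes B}B$.

Take $C=D$ with its universal pair $(\iota,\iota')$ and universal path. Let $\varepsilon\in\pi_0(D\otimes_AB)$ be the image of $e$ under $\iota\otimes1$. Put
$$u_i=\iota(t^i\varepsilon)\in\pi_0D\qquad(i\geq0).$$
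Each $u_i$ is idempotent, since $t$ is a ring automorphism. We have $u_0=1$. By (3.3), $u_1$ is the image of $e$ under $B\otimes_AB\to B'\to D$, so $u_1=0$. By Lemma 3.1, some iterated difference of the sequence $(u_i)$ vanishes identically.

Suppose $\pi_0D$ maps to a field of characteristic zero. In that field, $i\mapsto u_i$ is a polynomial function with values in $\{0,1\}$. It is therefore constant, which is a contradiction. So $\pi_0D\otimes\mathbb Q=0$, and $D$ is killed by a positive integer. Statement (1) follows from (N).

For (2), a lift of $e$ to $H_0(B\otimes B;\mathbb F_p)$ maps to $0$ in $H_0(B';\mathbb F_p)$ and to $1$ in $H_0(B;\mathbb F_p)$. So $0=1$ in $H_0(D;\mathbb F_p)$. If this holds for all $p$, then $D=0$ by (N). ∎

## 4. Proof of Theorem A

**Necessity.** Property (1) is Proposition 3.2 with $W=\mathbb S$. An element $k\in G$ induces an equivalence $\Theta_g\simeq\Theta_{kgk^{-1}}$, which gives (2). A path from $\iota$ to $\iota g$, concatenated with its translates, gives a path from $\iota$ to $\iota g^i$. So there is a ring map $\Theta_{g^i}\to\Theta_g$, which gives (3).

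**Sufficiency.** We generalize Mathew's example. Let $N$ satisfy (1)–(3). If $N$ is identically $1$, take the trivial extension $\mathbb Q\to\prod_G\mathbb Q$.

Otherwise, fix $g$ with $N(g)>1$. Both $N(g)$ and the order of $g$ are powers of a prime $p$. Let $R=\mathbb Z/N(g)$, and let $Z_g\to S^1$ be the principal $G$-bundle with monodromy $g$. Consider the cochain algebras
$$A_g=R^{S^1}\longrightarrow B_g=R^{Z_g}.$$
Clearly $A_g=B_g^{hG}$.

Local systems of $R$-modules on $S^1$ are modules over $R[z^{\pm1}]$, and their global sections functor $\Gamma$ preserves colimits. So the Künneth map
$$\Gamma(V)\otimes_{A_g}\Gamma(V')\to\Gamma(V\otimes_R V')$$
is an equivalence whenever $V$ lies in the localizing subcategory generated by the constant system $R[z^{\pm1}]/(z-1)$. This subcategory consists of the $V$ with $V[(z-1)^{-1}]=0$.

The pushforward of the constant system on $Z_g$ is such a $V$, because its monodromy has $p$-power order and $p$ is nilpotent in $R$. Therefore
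$$B_g\otimes_{A_g}B_g\simeq R^{Z_g\times_{S^1}Z_g}\simeq\prod_GB_g.$$
Since $Z_g$ is a finite free $G$-complex, $B_g^{tG}=0$. So $A_g\to B_g$ is a faithful $G$-Galois extension.

We compute the characteristic of $\pi_0\Theta_k(B_g)$ for $k\in G$.

* Suppose $k$ is conjugate into $\langle g\rangle$. Then $k$ preserves a component of $Z_g$. A path from a point of this component to its translate gives a ring map $\Theta_k(B_g)\to R$. Since $\Theta_k(B_g)$ is also an $R$-algebra, the characteristic is exactly $N(g)$.
* Otherwise, $k$ preserves no component. In $\pi_0\Theta_k(B_g)$, the idempotent of each component is both equal and orthogonal to its translate, so it is zero. These idempotents sum to $1$, so $\Theta_k(B_g)=0$.

Now take the product of the extensions $A_g\to B_g$ over all $g$ with $N(g)>1$. This is a faithful $G$-Galois extension. Inverting an invariant idempotent commutes with forming $\Theta_k$, so $\Theta_k(\prod B_g)\simeq\prod\Theta_k(B_g)$.

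For $k\ne1$, the characteristic of this product is the least common multiple of the $N(g)$ for which $k$ is conjugate into $\langle g\rangle$. By (2) and (3), this equals $N(k)$. ∎

## 5. Proof of Theorem B

By Theorem A(3), $\beta$ is an equivalence if and only if $\Theta_g=0$ for all $g$ of prime order. If $g$ has order $p$, then by Theorem A(1) and (N), $\Theta_g=0$ if and only if $\bar\Theta_g:=\Theta_g\otimes\mathbb F_p$ vanishes.

Fix a subgroup $H$ of order $p$. It remains to show that $dx_H=0$ if and only if $\bar\Theta_g=0$ for all $g\in H\setminus\{1\}$.

We work in $\mathbb F_p$-algebras and write $\mathrm{HH}$ for Hochschild homology over $\mathbb F_p$. Put $\bar B=B\otimes\mathbb F_p$ and $\bar A=B^{hH}\otimes\mathbb F_p$. By (G), $\bar A\to\bar B$ is faithful $H$-Galois. Let $\phi\in H^1(H;\mathbb F_p)=\mathrm{Hom}(H,\mathbb F_p)$ be the generator that defines $x_H$. The tautological loop is a map
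$$\bar A\to\mathrm{HH}(\bar A)^{S^1}\simeq\mathrm{HH}(\bar A)\oplus\Sigma^{-1}\mathrm{HH}(\bar A),$$
and its second component is $d$.

Let $g\in H\setminus\{1\}$, and let $\mathbb Z$ act on $\bar B$ through $g$. The colimit of this action in $\mathbb F_p$-algebras is $\bar\Theta_g$. So $\bar B\to\bar\Theta_g$ is a $\mathbb Z$-equivariant map of $\mathbb F_p$-algebras, for the trivial action on the target. Taking fixed points gives
$$\bar A=\bar B^{hH}\to\bar B^{h\mathbb Z}\to\bar\Theta_g^{S^1}.$$
This is a loop of algebra maps $\bar A\to\bar\Theta_g$, so it is classified by a map $\mathrm{HH}(\bar A)\to\bar\Theta_g$.

By naturality, the restriction of the displayed map to $\mathbb F_p^{BH}$ is the composite
$$\mathbb F_p^{BH}\xrightarrow{g^*}\mathbb F_p^{S^1}\to\bar\Theta_g^{S^1}.$$
Hence $\mathrm{HH}(\bar A)\to\bar\Theta_g$ sends $dx_H$ to the unit $\pm\phi(g)$. So $dx_H=0$ forces $\bar\Theta_g=0$.

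Conversely, suppose all these $\bar\Theta_g$ vanish. Then (3.2) gives $\mathrm{HH}(\bar A)\otimes_{\bar A}\bar B\simeq\mathrm{HH}(\bar B)$. By Galois descent, the circle-equivariant map $\mathrm{HH}(\bar A)\to\mathrm{HH}(\bar B)^{hH}$ is an equivalence. The image of $x_H$ in the target comes from the circle-equivariant map
$$\mathbb F_p^{hH}=\mathrm{HH}(\mathbb F_p)^{hH}\to\mathrm{HH}(\bar B)^{hH}.$$
The circle acts trivially on the source, so $dx_H=0$. ∎

## 6. Proof of Theorem D(1)

Fix a prime $p$ and $n\ge1$. We prove $(D_{n+1})$. Write $\mathbb T$ for the circle group. We use nonconnective K-theory. It differs from the connective version by a bounded above spectrum, so this choice does not affect $(D_{n+1})$.

We need the following results.

* **(K1)** A map of $\mathbb E_1$-rings that is a $T(n)$-equivalence and a $T(n+1)$-equivalence induces a $T(n+1)$-equivalence on $K$ [LMMT, Purity Theorem].
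* **(K2)** If a ring $R$ is $T(n)$-acyclic, then $K(R)$ is $T(n+1)$-acyclic [CMNN2, Thm. A].
* **(K3)** For connective $\mathbb E_1$-rings, the trace $K\to\mathrm{TC}$ is a $T(n+1)$-equivalence [LMMT, §1].
* **(K4)** On connective cyclotomic spectra, $\mathrm{TC}/p$ preserves colimits [CMM, Thm. 2.7]. Also, $\mathrm{TC}(Q)/p$ is the fibre of a map $Q^{h\mathbb T}/p\to Q^{t\mathbb T}/p$ [NS, Cor. 1.5].

The argument for the next lemma is taken from Yuan [Y].

**Lemma 6.1.** *If $P$ is a $T(n)$-acyclic ring with $\mathbb T$-action, then $P^{h\mathbb T}$ and $P^{t\mathbb T}$ are $T(n+1)$-acyclic.*

*Proof.* The identity of $P$ extends to a $\mathbb T$-equivariant ring map $\mathrm{THH}(P)\to P$. This gives ring maps
$$K(P)\to\mathrm{THH}(P)^{h\mathbb T}\to P^{h\mathbb T}\to P^{t\mathbb T}.$$
Now apply (K2). ∎

Let $R$ be a ring with $G$-action, and let $E$ be $K$ or $\mathrm{THH}$. By the Mackey functor construction of [CMNN2, §2], there is an $\mathbb E_\infty$-algebra $\mathbf E(R)$ in genuine $G$-spectra with
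$$\mathbf E(R)^H=E(\mathrm{Perf}(R)^{hH}).$$
For $E=\mathrm{THH}$ it carries a $\mathbb T$-action, because THH is lax symmetric monoidal as a functor to $\mathrm{Sp}^{B\mathbb T}$. Define
$$\Psi E(R)=(\widetilde{EG}\otimes\mathbf E(R))^G=\mathrm{cofib}\big(E(R)_{hG}\to E(\mathrm{Perf}(R)^{hG})\big).$$
This is a ring, and $E(R)^{tG}$ is an algebra over it. The composite
$$E(R)_{hG}\to E(\mathrm{Perf}(R)^{hG})\to E(R)^{hG}$$
is the norm map.

The induced objects generate a thick ideal of $\mathrm{Perf}(R)^{hG}$. This ideal is $\mathrm{Perf}(R\rtimes G)$, where the twisted group ring $R\rtimes G$ is an $\mathbb E_1$-ring with underlying spectrum $\bigoplus_GR$.

Let $\mathrm{St}(R)$ be the idempotent-complete Verdier quotient by this ideal. It is symmetric monoidal. Its unit has endomorphism ring $R^{tG}$, as one sees by resolving the unit by the skeleta of $EG$; compare [NS, §I.3]. Put
$$\Psi'E(R)=\mathrm{cofib}\big(E(R)_{hG}\to E(R\rtimes G)\big).$$
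Localization gives a cofibre sequence
$$\Psi'E(R)\to\Psi E(R)\to E(\mathrm{St}(R)).\tag{6.1}$$

**Proposition 6.2.** *Let $B$ be a ring with $G$-action. If $B^{tG}$ and $\Psi\mathrm{THH}(B)$ are $T(n)$-acyclic, then $\Psi K(B)$ is $T(n+1)$-acyclic.*

*Proof.* Let $b=\tau_{\ge0}B$.

*Step 1: the third term of (6.1).* The cofibre $B/b$ is bounded above, and so are its homotopy fixed points. Thus $B/b$, $(B/b)_{hG}$ and $(B/b)^{hG}$ are $T(j)$-acyclic for all $j\ge1$. It follows that $b^{tG}$ is $T(n)$-acyclic.

For $R\in\{b,B\}$, the ring $E(\mathrm{St}(R))$ is an algebra over $E(R^{tG})$. So $\mathrm{THH}(\mathrm{St}(R))$ is $T(n)$-acyclic. By (K2), $K(\mathrm{St}(R))$ is $T(n+1)$-acyclic.

*Step 2: passage to $b$.* The maps $b\to B$ and $b\rtimes G\to B\rtimes G$ are $T(j)$-equivalences for all $j\ge1$. THH preserves $T(n)$-equivalences of $\mathbb E_1$-rings, so $\Psi'\mathrm{THH}(b)\to\Psi'\mathrm{THH}(B)$ is a $T(n)$-equivalence. By (K1), $\Psi'K(b)\to\Psi'K(B)$ is a $T(n+1)$-equivalence.

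Together with Step 1 and (6.1), this has two consequences. First, $\Psi\mathrm{THH}(b)$ is $T(n)$-acyclic. Second, it suffices to prove that $\Psi'K(b)$ is $T(n+1)$-acyclic.

*Step 3: trace methods.* The spectrum $Q=\Psi'\mathrm{THH}(b)$ is a connective cyclotomic spectrum. By (K3) and (K4), $\Psi'K(b)$ is $T(n+1)$-equivalent to $\mathrm{TC}(Q)$.

By (6.1), $Q$ is $\mathbb T$-equivariantly the fibre of $\Psi\mathrm{THH}(b)\to\mathrm{THH}(\mathrm{St}(b))$. Both terms are $T(n)$-acyclic rings with $\mathbb T$-action. By Lemma 6.1, $Q^{h\mathbb T}$ and $Q^{t\mathbb T}$ are $T(n+1)$-acyclic. By (K4), so is $\mathrm{TC}(Q)$. ∎

**Proof of Theorem D(1).** By (G), we have $B^{tG}=0$ and, passing to dualizable objects, $\mathrm{Perf}(B)^{hG}\simeq\mathrm{Perf}(A)$.

The $B^{tG}$-algebra $\mathrm{THH}(B)^{tG}$ vanishes, so the norm map of $\mathrm{THH}(B)$ is an equivalence. Hence
$$\Psi\mathrm{THH}(B)\simeq F:=\mathrm{fib}\big(\mathrm{THH}(A)\to\mathrm{THH}(B)^{hG}\big).$$
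By Galois descent, $F\otimes_AB$ is the fibre of $\beta$, which is $T(n)$-acyclic by Theorem C. By faithfulness, $F$ is $T(n)$-acyclic.

Proposition 6.2 now shows that $\Psi K(B)$ is $T(n+1)$-acyclic. So is its algebra $K(B)^{tG}$. Therefore both maps
$$K(B)_{hG}\to K(A)\to K(B)^{hG}$$
are $T(n+1)$-equivalences. Finally, the norm $L_{T(n+1)}(K(B)_{hG})\to(L_{T(n+1)}K(B))^{hG}$ is an equivalence by Kuhn's Tate vanishing theorem [Ku]. This proves $(D_{n+1})$. ∎

## 7. Proof of Theorem D(2)

Let $k$ be a field of characteristic zero, and fix $m\geq1$. In this section a *weighted dga* is a homologically graded dg algebra over $k$ with an additional $\mathbb Z/m$-grading, called the weight. Signs depend only on the homological degree.

For a weighted dga $R$, let $\mathcal P(R)$ be the thick subcategory of the derived category of weighted right modules generated by the twists $R(i)$. Put $\kappa(R)=K_0(\mathcal P(R))$. If $R$ is commutative, then $\kappa(R)$ is a commutative ring, and $q=[R(1)]$ satisfies $q^m=1$.

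The first lemma uses the familiar link between Schur-finiteness and rationality of zeta functions; compare [MW].

**Lemma 7.1.** *If $R$ is commutative, every divisible subgroup of $\kappa(R)$ consists of nilpotent elements.*

*Proof.* Let $\chi\colon\kappa(R)\to\Omega$ be a ring map to a field. For $M\in\mathcal P(R)$, put
$$a_j=\chi[\mathrm{Sym}^j_RM],\qquad\zeta(M)=\sum_j a_jz^j.$$
The standard filtration on symmetric powers shows that $\zeta$ defines a homomorphism $\kappa(R)\to1+z\Omega[[z]]$.

The module $M$ is a retract of a module with finitely many cells, say $r$. Suppose a partition $\lambda$ contains an $(r+1)\times(r+1)$ square. Then the Schur functor $S_\lambda$ kills every super vector space of total dimension $r$. Filtering by cells gives $S_\lambda M=0$.

By the Jacobi–Trudi formula,
$$\det(a_{i+j})_{0\le i,j\le l}=\pm\chi[S_\lambda M]\quad\text{for }\lambda=(l^{\,l+1}).$$
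So these Hankel determinants vanish for all $l>r$. By Kronecker's criterion, $\zeta(M)$ is a rational function.

Rational functions with value $1$ at $0$ form a free abelian group. So $\zeta$ is trivial on any divisible subgroup. The coefficient of $z$ in $\zeta(a)$ is $\chi(a)$. Hence a divisible subgroup lies in every prime ideal. ∎

**Lemma 7.2.** *Let $R$ be commutative, and let $x\in R$ be a homogeneous cycle of weight $\pm1$. Let $R'=R[s]$ be the free graded-commutative extension with $ds=x$. Suppose $a\in\kappa(R)$ maps to zero in $\kappa(R')$. If $x$ has even degree, then $(1-q)a=0$. If $x$ has odd degree, then $a$ is nilpotent.*

*Proof.* If $x$ is even, then $R'=R\oplus Rs$ is a perfect $R$-module of class $1-q^{\pm1}$. Restriction of scalars gives $(1-q^{\pm1})a=0$.

Now let $x$ be odd. Then $x^2=0$, and $s$ is a polynomial variable. We use a version of the projective line from the proof of the fundamental theorem of K-theory.

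*Step 1: $R'$ as a localization.* Let $R'_j$ be the span of $1,s,\dots,s^j$ over $R$. Consider the weighted dga
$$U=\begin{pmatrix}R&R'_1\\0&R\end{pmatrix}\subset M_2(R').$$
Its rows $P_0=(R,R'_1)$ and $P_1=(0,R)$ are right modules. Let $X$ be the cone of the inclusion $P_1\to P_0$. Tensoring with the column module $(R',R')^{\mathsf T}$ gives a functor $\mathcal P(U)\to\mathcal P(R')$. It sends $P_0$ and $P_1$ to $R'$, and it kills $X$.

On full derived categories, the right adjoint sends $R'$ to the row module $(R',R')$. The unit $P_0\to(R',R')$ is the inclusion. Filter $(R',R')$ by the submodules $(R'_j,R'_{j+1})$, starting from $P_0$. Each successive quotient is a shift of a twist of $P_0/P_1\simeq X$.

So the cofibre of the unit lies in the localizing subcategory generated by the twists of $X$. Its target is right orthogonal to those twists. It follows that $\mathcal P(R')$ is the idempotent completion of the quotient of $\mathcal P(U)$ by the thick subcategory $\mathcal X$ generated by the twists of $X$.

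The localization sequence, together with the injectivity of $K_0$ under idempotent completion, now shows:
$$a\cdot[P_0]\text{ is the image of some }\alpha\in K_0(\mathcal X).$$

*Step 2: the endomorphisms of $X$.* The dg $R$-algebra $\mathrm{End}(X)$ is free over $R$ on four elements. These are the two projections $e_0,e_1$ of $X=P_0\oplus\Sigma P_1$, the degree $-1$ element $\tau=e_0\tau e_1$ given by the inclusion, and $\sigma=s\tau$. The differential satisfies
$$de_0=-\tau,\qquad de_1=\tau,\qquad d\sigma=x\tau.$$
Put $\epsilon=xe_0-\sigma$. Then
$$d\epsilon=0,\qquad\epsilon^2=-x\sigma=x\epsilon.$$
So $S=R\oplus R\epsilon$ is a dg subalgebra. The quotient complex $\mathrm{End}(X)/S$ is spanned by $e_0$ and $\tau$, and it is acyclic. Hence $\mathcal X\simeq\mathcal P(S)$, and we regard $\alpha$ as an element of $\kappa(S)$.

*Step 3: a homotopy.* Let $c$ be a polynomial variable of degree and weight zero. Since $x^2=0$, there is a map of weighted dg $R$-algebras
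$$\varphi\colon S\to R[c],\qquad\epsilon\mapsto cx.$$
Let $\rho_0,\rho_1\colon U\to R$ be the two diagonal projections.

* Base change along $\rho_0$ sends $P_0$ to $R$. It sends $X$ to $R$, with $\epsilon$ acting by $x$.
* Base change along $\rho_1$ sends $P_0$ to $0$. It sends $X$ to $\Sigma R$, with $\epsilon$ acting by $0$.

Apply these two functors to the conclusion of Step 1. We obtain
$$\varphi(\alpha)|_{c=1}=a,\qquad\varphi(\alpha)|_{c=0}=0.$$
Thus $a$ lies in the image, under $c\mapsto1$, of the group
$$NK_0=\ker\big(\kappa(R[c])\xrightarrow{c\mapsto0}\kappa(R)\big).$$

By Tabuada [Ta, Thm. 1.2], nonconnective K-theory modulo any prime is $\mathbb A^1$-invariant for dg categories over $k$. So $NK_0$ is divisible. By Lemma 7.1, $a$ is nilpotent. ∎

**Proposition 7.3.** *If $R$ is commutative and $R(1)$ lies in the thick subcategory generated by $R$, then $1-q$ is nilpotent in $\kappa(R)$.*

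*Proof.* By hypothesis there is a split surjection $M\to R(1)$, where $M$ is built from $r$ untwisted cells $\Sigma^iR$. We induct on $r$, for all $R$ at once. If $r=0$, then $R\simeq0$.

If $r>0$, the restriction $\Sigma^iR\to M\to R(1)$ to the first cell is represented by a cycle $x$ of weight $\pm1$. Form $R'$ as in Lemma 7.2. Over $R'$ this restriction is null. So the split surjection factors through the quotient by the first cell, and $R'(1)$ is a retract of a module with $r-1$ untwisted cells.

By induction, some power $(1-q)^j$ maps to zero in $\kappa(R')$. By Lemma 7.2, $1-q$ is nilpotent in $\kappa(R)$. ∎

**Proof of Theorem D(2).** First let $G$ be cyclic of order $m$, and let $k$ be the $m$-th cyclotomic field. The map $K_0(A)\to K_0(A\otimes k)$ is rationally injective, by restriction of scalars. So we may assume that $A$ is a $k$-algebra.

Decomposing into characters of $G$, we can model $B$ with its action by a commutative weighted dga $R$. Galois descent identifies $\mathrm{Perf}(A)$ with $\mathcal P(R)$. Under this identification, $A$ corresponds to $R$, and $B$ corresponds to $\bigoplus_{i\in\mathbb Z/m}R(i)$.

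In particular, $R$ generates $\mathcal P(R)$ as a thick subcategory. By Proposition 7.3, $1-q$ is nilpotent. Since $q^m=1$, it follows that $q=1$ rationally. Hence $[B]=m$ in $K_0(A)\otimes\mathbb Q$.

For general $G$, Artin induction gives
$$1=\sum_Ha_H\big[\mathbb Q[G/H]\big]$$
in the rationalized representation ring, with $H$ cyclic and $a_H\in\mathbb Q$. Comparing dimensions gives $\sum a_H[G:H]=1$.

The additive functor $V\mapsto(B\otimes V)^{hG}$ sends $\mathbb Q[G/H]$ to the perfect $A$-module $B^{hH}$. The cyclic case applied to $B^{hH}\to B$, followed by restriction of scalars, gives $[B]=|H|\,[B^{hH}]$ in $K_0(A)\otimes\mathbb Q$. Therefore
$$1=\sum_Ha_H[B^{hH}]=\sum_H\frac{a_H}{|H|}[B]=\frac{[B]}{|G|}.$$
This implies $(*)$, and the descent statements follow from [CMNN1]. ∎

## 8. Local extensions

A $G$-Galois extension is *$T(n)$-local* if $A$ and $B$ are $T(n)$-local, $A\simeq B^{hG}$, and $h$ is only required to be a $T(n)$-equivalence. This includes $K(n)$-local Galois extensions, since $T(n)$- and $K(n)$-acyclicity agree for $L_n$-local spectra.

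**Corollary 8.1** (conjectured in [AR]; announced by Burklund–Clausen). *For every $T(n)$-local $G$-Galois extension with $n\geq1$, the maps $(D_{n+1})$ are equivalences.*

The rational case $n=0$ is contained in Theorem D(2).

*Proof.* By [Ku] and (G), the extension is $T(n)$-locally faithful, and each $B^{hH}\to B$ is a $T(n)$-local $H$-Galois extension.

*Step 1: comparison of categories* (compare [CMNN2, Prop. 4.15]). The functor $\mathrm{Perf}(A)\to\mathrm{Perf}(B)^{hG}$ is fully faithful. By (G), each object of the target comes from a dualizable $T(n)$-local $A$-module $M$. If $V$ is a finite spectrum of type $n$, then $M\otimes V$ is compact among $T(n)$-local $A$-modules. So it lies in the thick subcategory generated by $A\otimes V$.

Thus $V$ kills the Verdier quotient, and the endomorphism rings in that quotient are $T(n)$- and $T(n+1)$-acyclic. By (K1) and passage to filtered colimits, the functor induces a $T(n)$-equivalence on THH and a $T(n+1)$-equivalence on $K$. The same holds for subgroups of $G$.

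As at the end of §6, it now suffices to show that $\Psi K(B)$ is $T(n+1)$-acyclic.

*Step 2: groups of prime order.* If $|G|=p$, this follows from the $p$-group case [CMNN2, Cor. 4.16] and [Ku].

Suppose $|G|$ is a prime $\ell\ne p$. Proposition 3.2 with $W=T(n)$ shows that $\Theta_g$ is $T(n)$-acyclic for $g\ne1$. By (3.2), $\beta$ is a $T(n)$-equivalence.

Since $\ell$ is invertible, the Tate constructions vanish, and homotopy fixed points are natural retracts. Hence
$$\mathrm{THH}(A)\simeq(\mathrm{THH}(A)\otimes_AB)^{hG}\to\mathrm{THH}(B)^{hG}$$
is a $T(n)$-equivalence. So $\Psi\mathrm{THH}(B)$ is $T(n)$-acyclic, and Proposition 6.2 applies.

*Step 3: general groups.* By Step 2, the geometric fixed points $\Phi^C\mathbf K(B)$ are $T(n+1)$-acyclic for every subgroup $C$ of prime order.

The $G$-spectrum $\mathbf K(B)$ has multiplicative norms [CHLL, Cor. C]. (We may use connective K-theory here. Norms are used in a similar way in [BM].) For $C\le H$, the norm gives a ring map $\Phi^C\mathbf K(B)\to\Phi^H\mathbf K(B)$. So $\Phi^H\mathbf K(B)$ is $T(n+1)$-acyclic for all $H\ne1$.

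Isotropy separation gives a finite filtration of $\Psi K(B)$ whose quotients are homotopy orbits of these spectra. Hence $\Psi K(B)$ is $T(n+1)$-acyclic. ∎
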